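\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{Theo}{Theorem}
\newtheorem{Lemm}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\dv}{\,\mathrm{dv}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\seq}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Stability and uniqueness in the inverse nodal problem\\ on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether the nodal sets of the eigenfunctions of a Schr\"odinger operator determine its potential up to an additive constant. We prove that they do, in every dimension $n\geq2$ and on every connected open subset of a closed Riemannian manifold, in particular on every bounded Euclidean domain. They also determine the conformal factor of the metric up to scale. On smooth domains we obtain a H\"older estimate for the potential from finitely many approximately known nodal sets. On a negatively curved closed surface, the nodal lines of any infinite family of eigenfunctions, observed in an arbitrarily small open set, determine the potential everywhere.
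\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the following inverse spectral problem: recover the potential, or the conformal factor of the metric, from the zero sets of the eigenfunctions. Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $n\geq2$, and let $\Omega\subset M$ be nonempty, connected and open. Up to isometry, this covers closed manifolds, interiors of compact manifolds with boundary, and all bounded domains of $\R^n$. For a real potential $q\in L^\infty(\Omega)$, consider
\begin{equation}\label{eig}
(-\Delta_g+q)\phi=\lambda\phi\quad\text{in }\Omega,\qquad \phi\in H^1_0(\Omega).
\end{equation}
The data are the nodal sets $Z(\phi)=\{x\in\Omega:\phi(x)=0\}$ of the real solutions. Physically, one records the points of a membrane that stay at rest in each mode, and measures neither amplitudes nor frequencies. These data do not change if a constant is added to $q$, or if the operator is multiplied by a positive constant. The inverse nodal problem asks whether there is any other ambiguity.
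\medskip

On an interval the problem was introduced and solved by McLaughlin \cite{Mc}. Reconstruction formulas are due to Hald and McLaughlin \cite{HM1}, and stability was studied by Law and Tsay \cite{LT}. The closest earlier work is the memoir \cite{HM2} of Hald and McLaughlin, which treats smooth potentials on a rectangle whose sides satisfy a Diophantine condition. They show that most eigenfunctions are close to products of sines, and they read off $q$ from the first eigenvalues of small approximate nodal domains. For densities on rectangles see Lee and McLaughlin \cite{LM}, for three-dimensional boxes see Karpeshina and McLaughlin \cite{KM}, and for metrics on rectangles and tori see Klawonn \cite{Kl}.
\medskip

These results start from a problem with separated variables. On a general domain there is no asymptotic description of individual eigenfunctions, and nodal domains need not be small: spherical harmonics of high degree may have only two of them \cite{Le}. As far as we know, uniqueness was open on general domains. Theorems of Borg--Levinson type \cite{NSU,CS,BD}, including those with sparse data \cite{FK}, use the eigenvalues together with values or normal derivatives of the eigenfunctions, and so do not apply here.
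\medskip

The last steps of our stability proof follow the scheme that Bellassoued and Dos Santos Ferreira \cite{BD} used for the hyperbolic Dirichlet-to-Neumann map. There, Green's formula converts the data into an integral of $q_1-q_2$ against a product of solutions. Geometrical optics solutions turn this integral into information along geodesics, and optimizing the frequency gives a H\"older estimate. In our problem no solution can be prescribed, and Green's formula on the nodal domains yields only one inequality for each eigenfunction. The first new point is that a trace inequality forces these inequalities to be almost equalities on average, which is enough to bring in geometrical optics solutions. The second is that, on a surface, the Wronskian of two eigenfunctions with the same nodal lines is so small that it detects the phase shift along a single geodesic.
\medskip

The comparison of first eigenvalues on a nodal domain is already the basic tool of \cite{HM2}. Our treatment of products of transversal waves follows H\"ormander's proof of the Carleson--Sj\"olin theorem \cite{Ho}. For negatively curved surfaces we rely on the control estimate of Dyatlov, Jin and Nonnenmacher \cite{DJN}, and on the injectivity of the ray transform \cite{GK,DS}.

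\subsection{Eigenfunctions of the Schr\"odinger operator}

Let $A_q$ be the Dirichlet realization of $-\Delta_g+q$ in $L^2(\Omega)$. We denote its eigenvalues by $\lambda_{1,q}\leq\lambda_{2,q}\leq\dots$, and we fix any corresponding real orthonormal basis $(\phi_{k,q})$. These functions belong to $\mathcal{C}^1(\Omega)$. We write $Z_{k,q}=Z(\phi_{k,q})$.

Suppose that $\norm{q}_{L^\infty}\leq M_0$. The heat kernel of $A_q$ is then at most $e^{tM_0}$ times that of $M$. Hence, for $0<h\leq1$,
\begin{equation}\label{diag}
\sum_ke^{-h^2\lambda_{k,q}}\phi_{k,q}(x)^2\leq Ch^{-n},\qquad
\#\{k:\lambda_{k,q}\leq8h^{-2}\}\leq C_0h^{-n}.
\end{equation}
Moreover $(4\pi t)^{n/2}e^{-tA_q}(x,x)\to1$ boundedly in $\Omega$ as $t\to0$. Karamata's theorem therefore gives Weyl's laws
\begin{equation}\label{weyl}
\lambda_{k,q}\sim c_n\Big(\frac{k}{\mathrm{vol}_g\Omega}\Big)^{2/n},\qquad
\frac1N\sum_{k\leq N}\int_\Omega\rho\,\phi_{k,q}^2\dv\longrightarrow\frac{1}{\mathrm{vol}_g\Omega}\int_\Omega\rho\dv
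\end{equation}
for every bounded $\rho$.

\subsection{Statement of the main results}

The admissible potentials for the stability estimate form the set
$$
\mathscr{Q}(M_0)=\{q\text{ real}:\ \norm{q}_{L^\infty(\Omega)}+\norm{q}_{H^1(\Omega)}\leq M_0\}.
$$
The error in the first $N$ nodal sets is measured by
$$
\delta_N=\max_{k\leq N}\ \sup_{x\in Z_{k,q_2}}\mathrm{dist}\big(x,Z_{k,q_1}\cup\p\Omega\big),
$$
where the supremum over an empty set is $0$.

\begin{Theo}\label{Th1}
Assume that $\Omega$ has smooth or empty boundary, and let $K\subset\Omega$ be compact. For all $q_1,q_2\in\mathscr{Q}(M_0)$ and all $N\geq1$,
$$
\inf_{m\in\R}\norm{q_1-q_2-m}_{L^2(K)}\leq C\,(N^{-1}+\delta_N)^{\kappa},\qquad\kappa=\frac{1}{36n},
$$
where $C$ depends only on $M$, $g$, $\Omega$, $K$ and $M_0$.
\end{Theo}

Uniqueness requires no regularity of the boundary or of the potentials, and only part of the data. A set $\mathscr{N}$ of positive integers has upper density one if $\limsup_N\#\{k\in\mathscr{N}:k\leq N\}/N=1$.

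\begin{Theo}\label{Th2}
Let $\Omega$ be any nonempty connected open subset of $M$, and let $q_1,q_2\in L^\infty(\Omega)$ be real. If $Z_{k,q_2}\subset Z_{k,q_1}$ for all $k$ in a set of upper density one, then $q_1-q_2$ is constant.
\end{Theo}

For the next statement we display the dependence on the metric.

\begin{Theo}\label{Th3}
Let $\Omega$, $q_1$, $q_2$ be as in Theorem \ref{Th2}, and let $c\in\mathcal{C}^\infty(M)$ be positive. If $Z_{k,q_2}(cg)\subset Z_{k,q_1}(g)$ for all $k$ in a set of upper density one, then $c$ and $cq_2-q_1$ are constant in $\Omega$.
\end{Theo}

\subsection{Sparse nodal data}

In dimension two far fewer data suffice. Let $n=2$, let $q_1,q_2$ be real, smooth and bounded, and let $O\subset\Omega$ be open. A \emph{matching sequence in $O$} is a sequence of pairs $(u_j,v_j)$ of real normalized eigenfunctions, of $A_{q_2}$ and $A_{q_1}$ respectively, such that
$$
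Z(u_j)\cap O\subset Z(v_j),
$$
and whose eigenvalues tend to infinity at a bounded distance from each other. By the min-max principle, the distance is automatically bounded if $u_j$ and $v_j$ have the same index.

Let $h_j^{-2}$ be the eigenvalue of $u_j$. We say that $(u_j)$ has semiclassical measure $\nu$ if $\seq{\Op_{h_j}(a)u_j,u_j}\to\int a\dd\nu$ for all $a\in\mathcal{C}_0^\infty(T^*\Omega)$. Such a measure exists along a subsequence, is carried by $S^*\Omega$, and is invariant under the geodesic flow when $\Omega=M$ \cite[Chapter 5]{Zw}.

\begin{Theo}\label{Th4}
Let $O$ be connected and let $(u_j,v_j)$ be a matching sequence in $O$. Assume that $(u_j)$ has a semiclassical measure whose support contains two linearly independent covectors above each point of $O$, and that $v_j$ does not tend to $0$ in $L^2_{\rm loc}(O)$. Then $q_1-q_2$ is constant in $O$.
\end{Theo}

On any rectangle, this applies to eigenfunctions that are close to products of sines with comparable frequencies. If both eigenbases are quantum ergodic, it applies along a subsequence of any set of indices of positive upper density.

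The hypothesis on the covectors cannot be dropped. On $(0,\pi)^2$ take $q_1=0$ and $q_2=q_2(x_2)$, and let $a$ be the Dirichlet ground state of $-\p_{x_2}^2+q_2$. Then $\sin(jx_1)a(x_2)$ and $\sin(jx_1)\sin x_2$ have the same nodal lines for every $j$.

\begin{Theo}\label{Th5}
Let $\Omega=M$ be a closed connected oriented surface with Anosov geodesic flow, for instance a surface of negative curvature. Let $O$ be any nonempty open set. If there is a matching sequence in $O$, then $q_1-q_2$ is constant on all of $M$.
\end{Theo}

We do not obtain a reconstruction formula like that of \cite{HM2}, and we do not treat pairs of metrics that are not conformal.
\medskip

Sections 2 and 3 contain the facts we need about nodal sets and about the ray transform. The geometrical optics solutions are built in Section 4. Theorems \ref{Th1} and \ref{Th2} are proved in Section 5, Theorem \ref{Th3} in Section 6, and Theorems \ref{Th4} and \ref{Th5} in Section 7.

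\section{Preliminaries}

Norms without a subscript are $L^2$ norms or operator norms on $L^2$. We use Green's formula in two forms. First, let $w\in H^1_0(\Omega)$ be real, with $(-\Delta_g+q-\lambda)w=f\in L^2$, and let $\chi\in\mathcal{C}^\infty(M)$ be real. Testing the equation with $\chi^2w$ gives
\begin{equation}\label{ims}
\int_\Omega\big(|\nabla(\chi w)|^2+(q-\lambda)\chi^2w^2\big)\dv=\int_\Omega\big(|\nabla\chi|^2w^2+\chi^2wf\big)\dv.
\end{equation}
The second form is the classical Picone identity. It needs no regularity of the nodal set.

\begin{Lemm}\label{picone}
Let $\phi$ be a real solution of \eqref{eig}. If $\psi\in H^1_0(\Omega)$ is real, continuous in $\Omega$, and vanishes on $Z(\phi)$, then
$$
\int_{\Omega\setminus Z(\phi)}\Big|\nabla\psi-\frac{\psi}{\phi}\nabla\phi\Big|^2\dv\leq\int_\Omega\big(|\nabla\psi|^2+(q-\lambda)\psi^2\big)\dv.
$$
\end{Lemm}

\begin{proof}
If $\psi$ has compact support in $\Omega\setminus Z(\phi)$, testing \eqref{eig} with $\psi^2/\phi$ gives equality. In general, take $\theta_m\in\mathcal{C}_0^\infty(\Omega)$ converging to $\psi$ in $H^1$. For $\varepsilon>0$ the function
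$$
\min\big(\theta_m^+,(\psi^+-\varepsilon)^+\big)-\min\big(\theta_m^-,(\psi^--\varepsilon)^+\big)
$$
is continuous, with compact support in $\Omega\setminus Z(\phi)$. It tends to $\psi$ in $H^1$ when $m\to\infty$ and then $\varepsilon\to0$. Fatou's lemma, applied along a subsequence, gives the inequality.
\end{proof}

In Sections 4 and 7 we use the semiclassical calculus of \cite{Zw}. By a \emph{cutoff} we mean a pseudodifferential operator $\Op_h(a)$ with $a\in\mathcal{C}_0^\infty(T^*\Omega)$ and with compactly supported kernel. We say that it is microlocalized in a set if that set contains $\supp a$.

\section{The geodesic ray transform}

In this section $M$ is a surface as in Theorem \ref{Th5}. Let $G_t$ be the geodesic flow on $S^*M$ and $\pi$ the projection onto $M$. For $f\in\mathcal{C}^\infty(M)$ set
$$
\mathcal{I}f(z,T)=\int_0^Tf(\pi G_tz)\dd t.
$$
A smooth function whose integral over every closed geodesic vanishes is identically zero. This is due to Guillemin and Kazhdan \cite{GK} in negative curvature, and to Dairbekov and Sharafutdinov \cite{DS} for Anosov flows. We need the following consequence.

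\begin{Lemm}\label{ray}
Let $\mathcal{V}\subset S^*M$ be nonempty and open. If $\mathcal{I}f(z,T)=0$ whenever $T>0$, $z\in\mathcal{V}$ and $G_Tz\in\mathcal{V}$, then $f=0$.
\end{Lemm}

\begin{proof}
Let $\gamma$ be a closed geodesic of length $\ell$, and let $\varepsilon>0$. The flow is mixing, so it has the specification property \cite{Bo}. Thus there is $T_\varepsilon$ such that, for each integer $m\geq1$, some orbit segment starts in $\mathcal{V}$, reaches the vicinity of $\gamma$ within time $T_\varepsilon$, follows $\gamma$ within distance $\varepsilon$ for the time $m\ell$, and returns to $\mathcal{V}$ within a further time $T_\varepsilon$. The integral of $f$ over this segment vanishes, so
$$
m\Big|\int_\gamma f\Big|\leq2T_\varepsilon\norm{f}_{L^\infty}+m\ell\varepsilon\norm{\nabla f}_{L^\infty}.
$$
Letting $m\to\infty$ and then $\varepsilon\to0$ gives $\int_\gamma f=0$.
\end{proof}

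\section{Geometrical optics solutions}

The first construction parallels that of \cite[Section 4]{BD}, with the Schr\"odinger group in place of the wave group. Fix $x_0\in\Omega$. Choose a coordinate neighbourhood $X\Subset\Omega$ of $x_0$, and a ball $\Xi\subset\R^n$ centred at $0$ such that $|\xi|_{g(x)}\leq1$ on $X\times\Xi$. Let $\tau>0$ be small. For $0\leq t\leq\tau$ and $\xi\in\Xi$, the map
$$
\Gamma_{t,\xi}(x)=\exp_x(2t\xi^\sharp)
$$
is then a diffeomorphism from $X$ onto a relatively compact subset of $\Omega$. Let $J_{t,\xi}$ be its Jacobian with respect to the Riemannian volume. For $a\in\mathcal{C}_0^\infty(X)$ put
$$
a_{t,\xi}=\big(aJ_{t,\xi}^{-1/2}\big)\circ\Gamma_{t,\xi}^{-1}.
$$

\begin{Lemm}\label{go}
Let $\norm{q}_{L^\infty}\leq M_0$, $0<h\leq1$ and $\xi\in\Xi$. There is a real function $S_\xi$, independent of $a$, such that
\begin{equation}\label{go1}
\norm{e^{-i\tau hA_q}\big(ae^{ix\cdot\xi/h}\big)-a_{\tau,\xi}\,e^{iS_\xi/h}}\leq Ch\norm{a}_{H^2}.
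\end{equation}
Moreover, if $\Lambda\geq4h^{-2}$ and $\Pi=\mathbf{1}_{(-\infty,\Lambda]}(A_q)$, then
\begin{equation}\label{go2}
\norm{(1-\Pi)\big(ae^{ix\cdot\xi/h}\big)}\leq Ch\norm{a}_{H^2}.
\end{equation}
The constant $C$ does not depend on $q$, $a$, $\xi$, $h$ or $\Lambda$.
\end{Lemm}

\begin{proof}
The eikonal equation $\p_tS+|\nabla S|^2=0$ with $S|_{t=0}=x\cdot\xi$ has the characteristics $t\mapsto\Gamma_{t,\xi}(x)$. It therefore has a smooth solution on the region that they cover. The amplitude $b=a_{t,\xi}$ solves the transport equation
$$
\p_tb+2\seq{\nabla S,\nabla b}+(\Delta_gS)\,b=0,
$$
and it has compact support in $\Omega$. Hence
$$
(i\p_t-hA_q)\big(be^{iS/h}\big)=h(\Delta_gb-qb)\,e^{iS/h}.
$$
Duhamel's formula gives \eqref{go1}, with $S_\xi=S|_{t=\tau}$.

For \eqref{go2}, let $w_m=a\,|\xi|_{g}^{2m}e^{ix\cdot\xi/h}$ for $m\geq0$. Then $h^2A_qw_m=w_{m+1}+r_m$, with $\norm{r_m}\leq Ch(1+m)^2\norm{a}_{H^2}$. Since $h^2A_q\geq4$ on the range of $1-\Pi$,
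$$
\norm{(1-\Pi)w_m}\leq\tfrac14\norm{(1-\Pi)w_{m+1}}+\tfrac14\norm{r_m}.
$$
The sequence $(w_m)$ is bounded in $L^2$, so iteration gives \eqref{go2}.
\end{proof}

The second construction is stationary and two-dimensional. It expresses a solution as a superposition of geometrical optics solutions.

\begin{Lemm}\label{rep}
Let $n=2$, let $q$ be smooth in an open set $O$, and put $L=-\Delta_g+q-h^{-2}$. Let $z=(x_0,\xi_0)\in S^*O$. There is an operator
$$
Tf(x)=h^{-1/2}\int_\R e^{i\Phi(x,s)/h}a(x,s;h)f(s)\dd s
$$
with the following properties. The phase is real and satisfies
$$
|d_x\Phi|_g=1,\qquad d_x\Phi(x_0,0)=\xi_0,\qquad\p_sd_x\Phi\neq0.
$$
The symbol $a$ is elliptic at $(x_0,0)$, and its support may be taken arbitrarily close to this point. There are a neighbourhood $\mathcal{U}$ of $z$ and a linear map $w\mapsto f_w$, with $\norm{f_w}\leq C\norm{w}_{L^2(O)}$, such that
\begin{equation}\label{rep1}
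\norm{R(w-Tf_w)}\leq Ch\norm{Lw}_{L^2(O)}+\mathcal{O}(h^\infty)\norm{w}_{L^2(O)}
\end{equation}
for every cutoff $R$ microlocalized in $\mathcal{U}$.
\end{Lemm}

\begin{proof}
This is the usual parametrix for an operator of principal type \cite[Chapters 10 and 12]{Zw}. Take coordinates centred at $x_0$ with $\p_{\xi_1}|\xi|_g^2\neq0$ at $z$. Near $z$, and modulo $\mathcal{O}(h^\infty)$, the operator $h^2L$ is the product of an elliptic operator and $hD_1-P(x,hD_2)$, where $P$ has real principal symbol. The evolution in $x_1$ generated by $P$ is bounded on $L^2(\R)$.

Localize $w$ microlocally near $z$, apply Duhamel's formula from the line $x_1=t$, and average over $t$ in a short interval. In a smaller neighbourhood of $z$, and up to the right side of \eqref{rep1}, $w$ then agrees with a solution of the homogeneous evolution equation. The datum of this solution on $x_1=0$ has norm at most $C\norm{w}_{L^2(O)}$. The WKB formula writes the solution as $Tf_w$, where $f_w$ is the semiclassical Fourier transform of the datum in the variable $\xi_{0,2}+s$. The phase $\Phi$ solves the eikonal equation with $\Phi(0,x_2,s)=x_2(\xi_{0,2}+s)$. Finally, cutting off $a$ near $(x_0,0)$ only shrinks $\mathcal{U}$.
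\end{proof}

The Cauchy--Schwarz inequality gives $\norm{Tf}_{L^\infty}\leq Ch^{-1/2}\norm{f}$. A microlocal partition of unity then yields the well-known bound
\begin{equation}\label{sup}
\norm{w}_{L^\infty(O')}+\norm{h\nabla w}_{L^\infty(O')}\leq Ch^{-1/2}\norm{w}_{L^2(O)}\qquad\text{if }Lw=0,\ O'\Subset O.
\end{equation}

\section{Stability estimate for the potential}

In this section $\Omega$ is arbitrary and $\norm{q_j}_{L^\infty}\leq M_0$. We write
$$
p=q_2-q_1,\qquad\phi_k=\phi_{k,q_1},\qquad\lambda_k=\lambda_{k,q_1},\qquad\mu_k=\lambda_{k,q_2}-\lambda_{k,q_1}.
$$
By the min-max principle, $|\mu_k|\leq2M_0$. We measure the mismatch of the nodal sets by
$$
\eta_k=\sup_{Z_{k,q_2}}|\phi_k|,\qquad d_k=\min\big(1,(1+|\lambda_k|)\eta_k\big),\qquad D_N=\frac1N\sum_{k\leq N}d_k.
$$
Thus $d_k=0$ when $Z_{k,q_2}\subset Z_{k,q_1}$. For real $\chi\in\mathcal{C}^\infty(M)$ define
$$
Q_k(\chi)=\int_\Omega\big(|\nabla\chi|^2+(p-\mu_k)\chi^2\big)\phi_k^2\dv,\qquad\varepsilon_k=Q_k(1).
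$$

\subsection{Preliminary estimates}

The nodal data enter only through the next lemma.

\begin{Lemm}\label{L51}
We have $Q_k(\chi)\geq-Cd_k\norm{\chi}_{\mathcal{C}^1}^2$.
\end{Lemm}

\begin{proof}
We may assume that $\norm{\chi}_{\mathcal{C}^1}=1$. The case $d_k=1$ is trivial, so let $d_k<1$; then $\eta_k<1$. The function
$$
\psi=\chi\,\mathrm{sign}(\phi_k)\,(|\phi_k|-\eta_k)^+
$$
belongs to $H^1_0(\Omega)$, is continuous, and vanishes on $Z_{k,q_2}$. Almost everywhere,
$$
|\nabla\psi|\leq|\nabla(\chi\phi_k)|+\eta_k|\nabla\chi|,\qquad|\psi^2-\chi^2\phi_k^2|\leq2\eta_k\chi^2|\phi_k|.
$$
Lemma \ref{picone}, applied to $\phi_{k,q_2}$, therefore gives
$$
0\leq\int_\Omega\big(|\nabla(\chi\phi_k)|^2+(q_2-\lambda_{k,q_2})\chi^2\phi_k^2\big)\dv+C(1+|\lambda_k|)\eta_k.
$$
Since $q_2-\lambda_{k,q_2}=(q_1-\lambda_k)+(p-\mu_k)$, the integral equals $Q_k(\chi)$ by \eqref{ims}.
\end{proof}

The opposite inequality holds on average for $\chi=1$, whatever the nodal sets are.

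\begin{Lemm}\label{L52}
For every $h\in(0,1]$ there is $\Lambda\in[4h^{-2},8h^{-2}]$ such that
$$
\sum_{\lambda_k\leq\Lambda}\varepsilon_k\leq Ch^{2-n}.
$$
\end{Lemm}

\begin{proof}
Put $\Sigma(\Lambda)=\sum_{\lambda_k\leq\Lambda}\varepsilon_k$. We have $\varepsilon_k=\seq{A_{q_2}\phi_k,\phi_k}-\lambda_{k,q_2}$. The sum of the first $N$ eigenvalues of $A_{q_2}$ is the minimum of its trace over subspaces of dimension $N$. Hence $\Sigma(\Lambda)\geq0$ for all $\Lambda$.

Let $t=h^2$. The inequality $e^{-t\mu_k}\geq1-t\mu_k$ gives
$$
\Tr e^{-tA_{q_2}}\geq\sum_ke^{-t\lambda_k}(1-t\mu_k).
$$
The Golden--Thompson inequality \cite[Chapter 8]{Si} gives
$$
\Tr e^{-tA_{q_2}}\leq\Tr\big(e^{-tA_{q_1}}e^{-tp}\big)\leq\sum_ke^{-t\lambda_k}\big(1-t\seq{p\phi_k,\phi_k}+Ct^2\big).
$$
Now $\varepsilon_k=\seq{p\phi_k,\phi_k}-\mu_k$. Comparing the two bounds and using \eqref{diag}, we find
$$
t\int_\R e^{-t\Lambda}\Sigma(\Lambda)\dd\Lambda=\sum_ke^{-t\lambda_k}\varepsilon_k\leq Ct^{1-n/2}.
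$$
Since $\Sigma\geq0$, we may restrict the integral to $[4/t,8/t]$, and the lemma follows.
\end{proof}

Given $N\geq C_0$, we define $h$ by $N=C_0h^{-n}$ and take $\Lambda$ from Lemma \ref{L52}. By \eqref{diag}, $\lambda_k\leq\Lambda$ implies $k\leq N$. Let $\tilde p\in\mathcal{C}^\infty(M)$ be real with $\norm{\tilde p}_{L^\infty}\leq2M_0$, and set
$$
B=1+\norm{\tilde p}_{\mathcal{C}^2},\qquad V=h^n\sum_{\lambda_k\leq\Lambda}\norm{(\tilde p-\mu_k)\phi_k}^2.
$$

\begin{Lemm}\label{L53}
We have $V\leq C\big(\norm{p-\tilde p}^2+B(h^2+D_N)^{1/2}\big)$.
\end{Lemm}

\begin{proof}
Let $0<s\leq1/B$ and $\chi=1-s(\tilde p-\mu_k)$. Then $\norm{\chi}_{\mathcal{C}^1}\leq C$, and Lemma \ref{L51} gives
$$
-Cd_k\leq Q_k(\chi)\leq\varepsilon_k-2s\int_\Omega(p-\mu_k)(\tilde p-\mu_k)\phi_k^2\dv+Cs^2B^2.
$$
Since $2(p-\mu_k)(\tilde p-\mu_k)\geq(\tilde p-\mu_k)^2-(p-\tilde p)^2$, it follows that
$$
\norm{(\tilde p-\mu_k)\phi_k}^2\leq\norm{(p-\tilde p)\phi_k}^2+s^{-1}(\varepsilon_k+Cd_k)+CsB^2.
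$$
Sum over $\lambda_k\leq\Lambda$, and use \eqref{diag} and Lemma \ref{L52}. This gives
$$
V\leq C\big(\norm{p-\tilde p}^2+s^{-1}(h^2+D_N)+sB^2\big).
$$
We conclude by taking $s=(h^2+D_N)^{1/2}/(2B)$.
\end{proof}

So multiplication by $\tilde p$ is close, on average, to an operator that is diagonal in the eigenbasis. Such an operator is a conserved quantity. Testing it on geometrical optics solutions shows that $\tilde p$ is almost constant along geodesics.

\begin{Lemm}\label{L54}
For every compact $K\subset\Omega$,
$$
\inf_{m\in\R}\norm{\tilde p-m}_{L^2(K)}^2\leq C_K(V+h^2B^2).
$$
\end{Lemm}

\begin{proof}
Fix $x_0\in\Omega$ and use the notation of Lemma \ref{go} with $q=q_1$. Put $U=e^{-i\tau hA_{q_1}}$. Let $\Theta$ be the bounded operator defined by $\Theta\phi_k=\mu_k\phi_k$, and put $Y=\tilde p-\Theta$. The operators $U$, $\Theta$ and $\Pi$ commute, so
$$
[\tilde p,U]=[Y,U],\qquad\norm{Y}\leq C,\qquad\norm{Y\Pi U}_{\rm HS}^2=\norm{Y\Pi}_{\rm HS}^2=h^{-n}V.
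$$
Take a real $a\in\mathcal{C}_0^\infty(X)$ equal to $1$ near $x_0$, and let $w_\xi=ae^{ix\cdot\xi/h}$. By \eqref{go2},
$$
\norm{[\tilde p,U]w_\xi}\leq\norm{Y\Pi Uw_\xi}+\norm{Y\Pi w_\xi}+Ch.
$$
Plancherel's theorem gives $\int|\seq{w_\xi,f}|^2\dd\xi\leq Ch^n\norm{f}^2$ for all $f$. Summing over an orthonormal basis, we get $\int\norm{Ew_\xi}^2\dd\xi\leq Ch^n\norm{E}_{\rm HS}^2$ for every Hilbert--Schmidt operator $E$. Therefore
\begin{equation}\label{upper}
\int_\Xi\norm{[\tilde p,U]w_\xi}^2\dd\xi\leq C(V+h^2).
\end{equation}

On the other hand, apply \eqref{go1} to the amplitudes $a$ and $\tilde pa$, and change variables by $\Gamma_{\tau,\xi}$. We obtain
\begin{equation}\label{lower}
\Big(\int_X\big|\tilde p(\Gamma_{\tau,\xi}(x))-\tilde p(x)\big|^2a(x)^2\dv\Big)^{1/2}\leq\norm{[\tilde p,U]w_\xi}+ChB.
\end{equation}
There is a neighbourhood $X_1$ of $x_0$, on which $a=1$, with the following property: for each $x\in X_1$, the map $\xi\mapsto\Gamma_{\tau,\xi}(x)$ is a diffeomorphism from $\Xi$ onto a set containing $X_1$. Its Jacobian is bounded. Hence \eqref{upper} and \eqref{lower} give
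$$
\int_{X_1}\int_{X_1}|\tilde p(y)-\tilde p(x)|^2\dv(x)\dv(y)\leq C(V+h^2B^2).
$$
This bounds the $L^2$ distance on $X_1$ between $\tilde p$ and its mean value there. Since $\Omega$ is connected, $K$ is covered by finitely many such sets with connected union. Comparing the mean values on overlapping sets completes the proof.
\end{proof}

\subsection{End of the proof of Theorems \ref{Th1} and \ref{Th2}}

Lemmas \ref{L53} and \ref{L54} give, for all $N\geq C_0$,
\begin{equation}\label{main}
\inf_{m\in\R}\norm{p-m}_{L^2(K)}^2\leq C\Big(\norm{p-\tilde p}^2+B^2\big(N^{-2/n}+D_N\big)^{1/2}\Big).
\end{equation}
After increasing $C$, this holds for $N<C_0$ as well. The constant does not depend on $\tilde p$.

Under the hypothesis of Theorem \ref{Th2}, $D_N\to0$ along a subsequence. Pass to the limit along it, and then let $\tilde p\to p$ in $L^2(\Omega)$. We find that $p$ is constant on every compact subset of $\Omega$. This proves Theorem \ref{Th2}.
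\medskip

In the setting of Theorem \ref{Th1}, extend $p$ to $M$ with $\norm{p}_{H^1(M)}\leq C$ and $|p|\leq2M_0$. For $0<\varepsilon\leq2$, let $\tilde p=e^{\varepsilon^2\Delta_g}p$, where the heat semigroup is that of $M$. Then $\norm{p-\tilde p}\leq C\varepsilon$ and $B\leq C\varepsilon^{-2}$. Choosing $\varepsilon=(N^{-2/n}+D_N)^{1/12}$ in \eqref{main} gives
\begin{equation}\label{rate}
\inf_{m\in\R}\norm{p-m}_{L^2(K)}\leq C\big(N^{-2/n}+D_N\big)^{1/12}.
\end{equation}

By \eqref{diag}, $\norm{\phi_k}_{L^\infty}\leq C(1+|\lambda_k|)^{n/4}$. Elliptic regularity then gives $\norm{\nabla\phi_k}_{L^\infty}\leq C(1+|\lambda_k|)^{1+n/4}$. The function $\phi_k$ vanishes on $Z_{k,q_1}\cup\p\Omega$, and $1+|\lambda_k|\leq Ck^{2/n}$. Hence, for $k\leq N$,
$$
d_k\leq C(1+|\lambda_k|)^{2+n/4}\delta_N\leq Ck^{5/2}\delta_N.
$$
Let $\vartheta=N^{-1}+\delta_N$. We may assume that $\vartheta\leq1$. Apply \eqref{rate} with $N$ replaced by $N'=\lfloor\vartheta^{-1/3}\rfloor$, which lies between $1$ and $N$. Its right side is then at most
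$$
C\big(\vartheta^{2/(3n)}+\vartheta^{1/6}\big)^{1/12}\leq C\vartheta^{1/(36n)}.
$$
This proves Theorem \ref{Th1}.\qed

\section{Uniqueness for the conformal factor}

We prove Theorem \ref{Th3}. Let $\lambda_k$ and $\phi_k$ refer to $(g,q_1)$, and let $\lambda_k'$ be the eigenvalues for $(cg,q_2)$. Let $\mathscr{N}$ be the given set of indices. By \eqref{weyl},
\begin{equation}\label{vol}
\frac{\lambda_k'}{\lambda_k}\longrightarrow r,\qquad\text{where }\int_\Omega(rc)^{n/2}\dv=\mathrm{vol}_g\Omega.
\end{equation}
Put $\sigma=c^{(n-2)/4}$, and let $\chi\in\mathcal{C}_0^\infty(\Omega)$ be real. For $k\in\mathscr{N}$, apply Lemma \ref{picone} in the metric $cg$ to $\psi=\chi\phi_k/\sigma$. Written in the metric $g$, it gives
$$
\int_\Omega\big(\sigma^2|\nabla\psi|^2+(q_2-\lambda_k')\,c\,\chi^2\phi_k^2\big)\dv\geq0.
$$
An integration by parts shows that
$$
\int_\Omega\sigma^2|\nabla\psi|^2\dv=\int_\Omega\Big(|\nabla(\chi\phi_k)|^2+\frac{\Delta_g\sigma}{\sigma}\chi^2\phi_k^2\Big)\dv.
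$$
Together with \eqref{ims}, this yields
$$
\int_\Omega(\lambda_k-c\lambda_k')\chi^2\phi_k^2\dv\geq-C_\chi,\qquad k\in\mathscr{N}.
$$
Divide by $\lambda_k$ and average over $k\leq N$, along values of $N$ for which the proportion of indices outside $\mathscr{N}$ tends to zero. By \eqref{weyl} and \eqref{vol}, we obtain $\int(1-rc)\chi^2\dv\geq0$. Thus $rc\leq1$ in $\Omega$, and the integral in \eqref{vol} forces $rc=1$.

Since $c$ is constant, $-\Delta_{cg}+q_2=c^{-1}(-\Delta_g+cq_2)$. Theorem \ref{Th2} now shows that $cq_2-q_1$ is constant.\qed

\section{Proof of Theorems \ref{Th4} and \ref{Th5}}

Let $(u,v)=(u_j,v_j)$ be a matching sequence in $O$; we omit the index $j$. Let $h^{-2}$ be the eigenvalue of $u$, and $h^{-2}-\mu$ that of $v$. Passing to a subsequence, we assume that $\mu\to\mu_\infty$ and that $(u_j)$ has a semiclassical measure $\nu$. With $p=q_2-q_1$ and $L=-\Delta_g+q_2-h^{-2}$, we have
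$$
Lu=0,\qquad Lv=(p-\mu)v.
$$
Define the Wronskian $W(w,w')=w\nabla w'-w'\nabla w$. Green's formula reads
\begin{equation}\label{green}
\int\chi\,(p-\mu)uv\dv=\int\seq{W(u,v),\nabla\chi}\dv,\qquad\chi\in\mathcal{C}_0^\infty(O).
\end{equation}
Below, $e=v-\beta u$ with $\beta\in\R$, and all constants are independent of $\beta$. Note that $W(u,e)=W(u,v)$ and $Le=Lv$.

\subsection{Estimates for the Wronskian}

\begin{Lemm}\label{L71}
For real $\chi\in\mathcal{C}_0^\infty(O)$,
$$
\norm{\chi W(u,v)}_{L^1}+h^{1/2}\norm{\chi W(u,v)}_{L^2}\leq C_\chi\big(\norm{e}^2+\norm{e}\norm{Le}\big)^{1/2},
$$
where the norms on the right are taken over $\supp\chi$.
\end{Lemm}

\begin{proof}
The function $\psi=\chi e$ vanishes on $Z(u)$. Outside $Z(u)$ we have
$$
\nabla\psi-\frac{\psi}{u}\nabla u=\chi\frac{W(u,v)}{u}+e\nabla\chi.
$$
By Lemma \ref{picone} and \eqref{ims}, the $L^2$ norm of $\chi W(u,v)/u$ outside $Z(u)$ is bounded by the right side of the stated inequality. On $Z(u)\cap O$ the Wronskian vanishes. It remains to multiply by $u$, using $\norm{u}=1$ for the $L^1$ bound and \eqref{sup} for the $L^2$ bound.
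\end{proof}

The natural size of the Wronskian is $h^{-1}$, so this is a gain. We now convert it into a microlocal statement.

\begin{Lemm}\label{L72}
Let $x_0\in O$, and let $z_i=(x_0,\xi_i)$, $i=1,2$, be linearly independent unit covectors. There are neighbourhoods $\mathcal{V}_i$ of $z_i$ such that, for all cutoffs $R_i$ microlocalized in $\mathcal{V}_i$,
$$
\norm{R_1u\otimes R_2v-R_1v\otimes R_2u}_{L^2(\Omega\times\Omega)}\leq Ch^{1/2}\mathcal{E},
$$
where $\mathcal{E}=\norm{e}_{L^2(O)}+\norm{Le}_{L^2(O)}$.
\end{Lemm}

\begin{proof}
The left side does not change when $v$ is replaced by $e$. Let $T_i$, with phase $\Phi_i$ and symbol $a_i$, be given by Lemma \ref{rep} at $z_i$. We choose the symbols with small supports. Let $f_i$ and $f_i'$ be the functions associated with $u$ and $e$. By \eqref{rep1} and the ellipticity of $h^2L$ away from $S^*\Omega$, we can write, near $x_0$,
$$
u=T_1f_1+T_2f_2+u_3+r,\qquad e=T_1f_1'+T_2f_2'+e_3+r'.
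$$
Here $u_3$ and $e_3$ are microlocalized outside fixed neighbourhoods of $z_1$ and $z_2$, and inside a neighbourhood of $S^*\Omega$ that we may take as thin as we wish. The remainders satisfy
$$
\norm{r}_{\mathcal{C}^1}=\mathcal{O}(h^\infty),\qquad\norm{r'}+\norm{h\nabla r'}\leq Ch\mathcal{E}.
$$
By \eqref{sup}, they contribute at most $Ch^{1/2}\mathcal{E}$ to the $L^2$ norm of $hW(u,e)$ near $x_0$.

Let $\zeta=\xi_1+\xi_2\neq0$. Two distinct circles meet in at most two points. Hence the only pairs of unit covectors at $x_0$ with sum $\zeta$ are $(\xi_1,\xi_2)$ and $(\xi_2,\xi_1)$. Let $R$ be a cutoff that is elliptic at $(x_0,\zeta)$ and microlocalized close to this point. Frequencies add under multiplication. So, if the neighbourhoods are small enough, $R$ annihilates modulo $\mathcal{O}(h^\infty)\mathcal{E}$ every product of the remaining terms, except the products of a $T_1$ term with a $T_2$ term. Therefore
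\begin{equation}\label{KF}
\norm{R\big(hW(u,e)\big)-R\mathcal{K}F}\leq Ch^{1/2}\mathcal{E},\qquad F=f_1\otimes f_2'-f_1'\otimes f_2,
\end{equation}
where $\mathcal{K}(f\otimes f')=hW(T_1f,T_2f')$. Explicitly,
$$
\mathcal{K}F(x)=h^{-1}\iint e^{i(\Phi_1(x,s)+\Phi_2(x,s'))/h}\,b(x,s,s';h)F(s,s')\dd s\dd s',
$$
with $b=ia_1a_2(\nabla\Phi_2-\nabla\Phi_1)+\mathcal{O}(h)$. Since $\xi_1\neq\xi_2$, one component of $b$ is elliptic at $(x_0,0,0)$.

Differentiating $|d_x\Phi_i|^2=1$ shows that the nonzero covector $\p_sd_x\Phi_i(x_0,0)$ is orthogonal to $\xi_i$. These two covectors are therefore independent, and the mixed Hessian of the phase of $\mathcal{K}$ is nondegenerate. Thus that component of $\mathcal{K}$ is an elliptic semiclassical Fourier integral operator associated with a canonical graph. The graph sends $(\rho_1,\rho_2)$ to $(x_0,\zeta)$, where $\rho_i=(0,-\p_s\Phi_i(x_0,0))\in T^*\R$. Such an operator is microlocally invertible. Hence there are cutoffs $P_i$ on $\R$, microlocally equal to the identity near $\rho_i$, such that
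$$
\norm{(P_1\otimes P_2)F}\leq C\norm{R\mathcal{K}F}+\mathcal{O}(h^\infty)\norm{F}\leq Ch^{1/2}\mathcal{E}.
$$
The last inequality follows from \eqref{KF} and Lemma \ref{L71}.

Finally, if $\mathcal{V}_i$ is small, then $R_iT_i=R_iT_iP_i+\mathcal{O}(h^\infty)$. By \eqref{rep1},
$$
R_1u\otimes R_2e-R_1e\otimes R_2u=(R_1T_1\otimes R_2T_2)(P_1\otimes P_2)F+\mathcal{O}(h\mathcal{E})
$$
in $L^2$, which proves the lemma.
\end{proof}

Suppose that $z_2\in\supp\nu$ and that $R_2$ is elliptic at $z_2$. Then $\norm{R_2u}$ is bounded below for small $h$. Taking the scalar product with $R_2u$ in the second variable gives
\begin{equation}\label{gain}
\norm{R_1(v-\tilde\beta u)}\leq Ch^{1/2}\mathcal{E},\qquad\tilde\beta=\frac{\seq{R_2v,R_2u}}{\norm{R_2u}^2}.
\end{equation}

\subsection{End of the proof of Theorem \ref{Th4}}

Pass to a subsequence along which the norm of $v$ on some compact subset of $O$ is bounded below, and $\seq{\Op_h(a)v,u}$ converges for every $a$. Call a complex number $\beta$ a \emph{ratio at $z$} if $R(v-\beta u)\to0$ for some cutoff $R$ elliptic at $z$. At a point of $\supp\nu$ there is at most one ratio.

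Let $z_2\in\supp\nu$ lie above $O$, and let $z_1$ be an independent unit covector at the same base point. Apply \eqref{gain} with $e=v$, so that $\mathcal{E}$ is bounded. It shows that $\lim\tilde\beta$ is a ratio at $z_1$. Suppose in addition that $\beta$ is a ratio at $z_2$. Taking $R_2$ microlocalized close to $z_2$ gives $\tilde\beta\to\beta$, so $\beta$ is also a ratio at $z_1$.

Now fix $x_0\in O$, and two independent covectors of $\supp\nu$ above it. By the previous paragraph they have a common ratio $\beta$. Every unit covector at $x_0$ is independent of one of them, so $\beta$ is a ratio at every point of $S^*_{x_0}\Omega$. By ellipticity away from $S^*\Omega$, it follows that $v-\beta u\to0$ in $L^2$ near $x_0$.

The function $u$ does not tend to zero on any open subset of $O$. Hence $\beta$ is real and locally constant as a function of $x_0$, and so it is constant on $O$. It is nonzero because $v$ does not tend to zero. Lemma \ref{L71} now gives $W(u,v)\to0$ in $L^1_{\rm loc}(O)$, and \eqref{green} becomes
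$$
\beta\int\chi\,(p-\mu_\infty)\dd\nu=0,\qquad\chi\in\mathcal{C}_0^\infty(O).
$$
The projection of $\supp\nu$ contains $O$, so $p=\mu_\infty$ in $O$.\qed

\subsection{End of the proof of Theorem \ref{Th5}}

We use \cite[Theorem 2]{DJN}: if $a\in\mathcal{C}_0^\infty(T^*M)$ does not vanish identically on $S^*M$, then for small $h$ and all $w\in H^2(M)$,
$$
\norm{w}\leq C\norm{\Op_h(a)w}+Ch^{-1}\log(1/h)\norm{(-h^2\Delta_g-1)w}.
$$
The term containing $q_2$ can be absorbed. Thus, for any cutoff $R$ that is elliptic at some point of $S^*M$,
\begin{equation}\label{djn}
\norm{w}\leq C\norm{Rw}+Ch\log(1/h)\norm{Lw}.
\end{equation}
Taking $w=u$ shows that $\supp\nu=S^*M$.

Fix independent unit covectors $z_1,z_2$ above a point of $O$, and cutoffs $R_i$ as in Lemma \ref{L72}, elliptic at $z_i$. Put
$$
e=v-\seq{v,u}u,\qquad w=v-\tilde\beta u.
$$
The function $Lw=Le=(p-\mu)v$ is bounded in $L^2(M)$. By \eqref{djn} and \eqref{gain},
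\begin{equation}\label{loop}
\begin{aligned}
\norm{e}\leq\norm{w}&\leq C\norm{R_1w}+Ch\log(1/h),\\
\norm{R_1w}&\leq Ch^{1/2}\big(\norm{e}+\norm{(p-\mu)v}_{L^2(O)}\big).
\end{aligned}
\end{equation}
In particular $e\to0$. After changing the sign of $v$ if necessary, $v-u\to0$ in $L^2(M)$. As in the previous proof, Lemma \ref{L71} and \eqref{green} give $p=\mu_\infty$ in $O$.

We now improve the rate. Put $\omega=|\mu-\mu_\infty|$, so that $\norm{(p-\mu)v}_{L^2(O)}\leq\omega$. Take a nonzero $\chi\geq0$ in \eqref{green}. The integral $\int\chi uv\dv$ has a positive limit, so Lemma \ref{L71} gives
$$
\omega\leq C\big(\norm{e}^2+\omega\norm{e}\big)^{1/2},\qquad\text{and hence}\qquad\omega\leq C\norm{e}.
$$
The second line of \eqref{loop} becomes $\norm{R_1w}\leq Ch^{1/2}\norm{w}$. Inserting this into the first line, we conclude that
\begin{equation}\label{small}
\norm{w}\leq Ch\log(1/h),\qquad\norm{R_1w}\leq Ch^{3/2}\log(1/h)=o(h).
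\end{equation}

It remains to extract the ray transform of $f=p-\mu_\infty$. Extend $G_t$ to $T^*M$ as the Hamiltonian flow of $|\xi|_g^2/2$, with generator $H$. For $a\in\mathcal{C}_0^\infty(T^*M)$,
$$
[L,\Op_h(a)]=\frac{2}{ih}\Op_h(Ha)+\mathcal{O}_{L^2\to L^2}(1).
$$
Since $Lu=0$, Green's formula on $M$ gives
$$
\seq{\Op_h(a)(p-\mu)v,u}=\seq{\Op_h(a)Lw,u}=\frac{2i}{h}\seq{\Op_h(Ha)w,u}+\mathcal{O}(\norm{w}).
$$
Let $\mathcal{V}$ be the elliptic set of $R_1$. If $Ha$ is supported in $\mathcal{V}$, the right side tends to zero by \eqref{small}. Therefore $\int af\dd\nu=0$ for every such $a$.

Let $z\in\mathcal{V}\cap S^*M$ and $T>0$ be such that $G_Tz\in\mathcal{V}$. Take a smooth $b\geq0$ supported near $z$, with $b(z)>0$, and set
$$
a=\int_0^Tb\circ G_{-t}\dd t.
$$
Then $Ha=b-b\circ G_{-T}$ is supported in $\mathcal{V}$. By the invariance of $\nu$,
$$
\int b(z')\,\mathcal{I}f(z',T)\dd\nu(z')=0.
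$$
Since $\nu$ has full support, $\int b\dd\nu>0$. Shrinking the support of $b$ to $z$ gives $\mathcal{I}f(z,T)=0$. By Lemma \ref{ray}, $f=0$ on $M$. This proves Theorem \ref{Th5}.\qed

\end{document}
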